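\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Small cap decoupling for the moment curve without loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $\ell^pL^p$ small cap decoupling inequalities for the moment curve in $\R^k$ hold with no subpolynomial factor, for every $p\geq2$, including the critical exponent. The result covers every cap width $R^{-\beta}$ with $\beta>1/k$ when $k\geq4$, and $1/k<\beta<1$ when $k=2,3$. It follows that the exponential sum conjecture of Demeter, Guth and Wang holds without its factor $N^\eps$ on every slab of polynomially small width, in every degree $k\geq3$. The proof converts the known estimates with $R^\eps$ losses into a superlevel set estimate which gains a power of the distance from the two extreme amplitudes.
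\end{abstract}

\section{Introduction}

In this paper we determine the small cap decoupling constants of the moment curve $\Gamma(t)=(t,t^2,\ldots,t^k)$ up to a bounded factor.

Let $k\geq 2$, and write
\[
K=\frac{k(k+1)}2,\qquad K'=\frac{k(k-1)}2 .
\]
For dyadic $s\le1$, let $\I(s)$ be the partition of $[0,1)$ into intervals $\tau=[t_\tau,t_\tau+s)$. Let $N$ be a power of $2$ and let $1\leq R\leq N^k$. The \emph{small cap} over $I\in\I(1/N)$ is
\[
\gamma_I=\Big\{\Gamma(t)+\sum_{j=2}^k\frac{a_j}{j!}\Gamma^{(j)}(t):\ t\in I,\quad |a_j|\leq N^{-j}\ \ (2\le j<k),\quad |a_k|\leq R^{-1}\Big\}.
\]
Let $D_p(N,R)$ be the least constant for which
\[
\Big\|\sum_If_I\Big\|_p^p\leq D_p(N,R)\sum_I\|f_I\|_p^p
\]
whenever $f_I\in L^p(\R^k)$ has Fourier support in $\gamma_I$. It is customary to write $N=R^\beta$. The value $\beta=1/k$ gives the canonical caps of \cite{BD,BDG}. The estimate
\begin{equation}\label{known}
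D_p(N,R)\lesssim_{\beta,p,\eps}R^\eps\big(N^{\frac p2-1}+N^{p-K'-1}R^{-1}\big),\qquad 2\le p<\infty,
\end{equation}
was proved by Demeter, Guth and Wang \cite{DGW} for $k=2$ and $\beta\leq1$, by Guth and Maldague \cite{GM2} for $k=3$ and $\beta\leq 1$, and recently by Jeong and Oh \cite[Theorem 1.4]{JO} for $k\geq4$ and all $\beta\geq1/k$. Square root cancellation and constructive interference show that both terms are necessary. They agree at the critical exponent $p=k(k-1)+2/\beta$.

The factor $R^\eps$ is not always an artifact. Bourgain \cite{B} showed that a logarithm is present for the canonical caps of the parabola at $p=6$. For small caps on the parabola, Johnsrude \cite{J} reduced the factor to $(\log R)^{18+3p}$, building on \cite{GMW,FGM,GM1}, and raised the question of whether it is unbounded for any other parameters. For canonical caps on the parabola and on positively curved hypersurfaces, lossless subcritical estimates have recently been obtained \cite{DFGGL,X1,X2}; see also \cite{LY}. I know of no improvement on $R^\eps$ for small caps when $k\geq3$. Our main result is the following.

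\begin{theorem}[Small cap decoupling without loss]\label{main}
Let $k\geq2$ and $\beta>1/k$. If $k\in\{2,3\}$, assume also that $\beta<1$. Then, for every $2\leq p<\infty$ and $N=R^\beta$,
\begin{equation}\label{mainest}
D_p(N,R)\leq C_{k,\beta,p}\big(N^{\frac p2-1}+N^{p-K'-1}R^{-1}\big).
\end{equation}
The same estimate holds for $\beta=1/k$, provided that $p\neq k(k+1)$.
\end{theorem}

Thus small caps carry no logarithm, even at the critical exponent. For exponential sums we obtain the following, where $e(u)=e^{2\pi iu}$.

\begin{corollary}[Mean values on slabs]\label{sums}
Put $\sigma_2=1$, $\sigma_3=5/2$, and $\sigma_k=k$ for $k\geq4$. Let $0<\sigma<\sigma_k$ and $2\le p<\infty$. For every integer $N\geq1$, every interval $H$ of length $N^{-\sigma}$, and all $|a_n|\leq1$,
\begin{equation}\label{sumest}
\int_{[0,1]^{k-1}\times H}\Big|\sum_{n=1}^Na_ne(nx_1+\cdots+n^kx_k)\Big|^pdx\leq C_{k,\sigma,p}\big(N^{\frac p2-\sigma}+N^{p-K}\big).
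\end{equation}
This also holds for $\sigma=0$ and $p\neq k(k+1)$. It fails for $(k,\sigma,p)=(2,1,4)$ and $(3,\frac52,7)$.
\end{corollary}

The conjecture of \cite{DGW} is \eqref{sumest} for $0\le\sigma\leq k-1$, with an additional factor $N^\eps$. The case $\sigma=0$ is Vinogradov's mean value theorem \cite{BDG,W}. For $k\geq3$, Corollary \ref{sums} removes that factor throughout the conjectured range, except at the single point $\sigma=0$, $p=k(k+1)$. Our method does not decide this remaining case.

Theorem \ref{main} is deduced from an estimate for superlevel sets. It says that only the amplitudes near $N^{1/2}$ and near $N$ contribute to the critical norm.

\begin{theorem}[Superlevel set estimate]\label{level}
Let $k$ and $\beta>1/k$ be as in Theorem \ref{main}, let $R\sim N^{1/\beta}$, and put $p=k(k-1)+2/\beta$. There is $c>0$ with the following property. If the $f_I$ are Schwartz, have Fourier support in $\gamma_I$, and satisfy $\|f_I\|_\infty\leq1$, then for $1\leq\lambda\leq N^{1/2}$,
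\[
\lambda^p\,\Big|\Big\{\Big|\sum_If_I\Big|>\lambda N^{1/2}\Big\}\Big|\lesssim\min\Big(\lambda,\frac{N^{1/2}}{\lambda}\Big)^{-c}\,\frac1N\sum_I\|f_I\|_2^2 .
\]
\end{theorem}

The proof uses \eqref{known} and the amplitude-dependent wave envelope type estimate of the preprint \cite{JO} as black boxes.

We write $A\lesssim B$ for $A\leq CB$, where $C$ may depend on $k$ and on fixed exponents, but not on $N$, $R$, the amplitude, or the functions. We write $A\sim B$ if $A\lesssim B\lesssim A$, and $A\lessapprox B$ if $A\lesssim_\eps N^\eps B$ for every $\eps>0$. We always assume that $N$ is large, since the results are trivial otherwise.

Section \ref{infra} gives an overview, fixes notation, and states the estimates we need. Theorem \ref{level} is proved in Section \ref{levelproof}. Theorem \ref{main} and Corollary \ref{sums} are proved in Section \ref{mainproof}. Section \ref{appendix} contains the proofs of three lemmas from Section \ref{infra}.

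\section{Infrastructure for proving Theorem \ref{level}}\label{infra}

\subsection{Overview of the argument}

We treat three ranges of amplitudes separately. Here $\eta>0$ is small.

When $\lambda\leq N^\eta$, we decouple into only $\lambda^{O(1)}$ canonical caps, at a cost of $\lambda^\eps$ rather than $N^\eps$. Each piece is pruned at a height slightly below $\lambda$. The bounded parts are estimated by decoupling. The tall parts are estimated in $L^4$, using the fact that the square function is bounded outside a very small set. This improves any known subcritical exponent, and after finitely many repetitions we pass the critical exponent of the small cap problem. The pruning and the splitting of the square function come from the high/low method of \cite{GMW}.

When $N^\eta\leq\lambda\leq N^{1/2-\eta}$, we save a power of $N$. The wave envelope type estimate expresses the superlevel set as a sum over angular scales. The terms from small angular scales gain a power by rescaling. The other terms are averages over large boxes. Such an average either loses a power in Jensen's inequality, or forces a much finer square function to be large, which is rare by decoupling for the cone. Cone decoupling is applied to square functions in a similar way in \cite{JO}.

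When $\lambda=\delta N^{1/2}$ with $\delta\geq N^{-\eta}$, the superlevel set is sparse. We pass repeatedly from a cap to its subcaps, merging nearby points of the set, until we reach a problem of size $\delta^{-O(1)}$. There can be about $\log\log N$ steps, so we cannot afford a constant factor at each one. We choose the scale of each step at random, and the product of all the losses is then $O(\delta^{-\eps})$. The use of separated clusters goes back to Tao's $\eps$-removal lemma \cite{T}. The random selection is adapted from random partitions of metric spaces \cite{CKR,MN}, and distinct clusters are kept apart by Kaufman's projection argument \cite{Ka}.

\subsection{Initial notation}

An \emph{$(N,R)$-family} is a collection of Schwartz functions $f_I$, $I\in\I(1/N)$, with Fourier support in $\gamma_I$ and $\|f_I\|_\infty\leq1$. For a dyadic interval $\tau$ of length $s\geq1/N$, put
\[
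F_\tau=N^{-1/2}\sum_{I\subseteq\tau}f_I,\qquad m_\tau=(sN)^{-1}\sum_{I\subseteq\tau}f_I,\qquad \E_\tau=\|F_\tau\|_2^2=\frac1N\sum_{I\subseteq\tau}\|f_I\|_2^2 .
\]
We drop the subscript when $\tau=[0,1)$. Note that $|m_\tau|\le1$. We write $U_\lambda=\{|F|>\lambda\}$.

A family has \emph{type $\sigma$} if $R\sim N^{k-\sigma}$. Thus $\sigma=k-1/\beta$, and the critical exponent is
\[
p_\sigma=2K-2\sigma .
\]
Put $q_2=4$, $q_3=8$, and $q_k=2K'$ for $k\geq4$, so that $q_k\geq\max(K+1,2K')$. We call $\sigma\geq0$ \emph{admissible} if $p_\sigma>q_k$. The hypothesis of Theorem \ref{level} says that $\sigma$ is positive and admissible.

Families have three elementary properties.
\begin{itemize}
\item \emph{Thickening.} An $(N,R)$-family is an $(N,R_1)$-family for every $1\leq R_1\leq R$.
\item \emph{Rescaling.} If $\tau\in\I(s)$ and $s^kR\geq1$, then $(f_I)_{I\subseteq\tau}$ becomes an $(sN,s^kR)$-family after a modulation and the linear change of variables $y_j=s^jx\cdot\Gamma^{(j)}(t_\tau)/j!$.
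\item \emph{Slicing.} For each fixed $x_k$, the functions $f_I(\cdot,x_k)$ form an $(N,N^{k-1})$-family in dimension $k-1$.
\end{itemize}

\subsection{Quoted estimates}

The \emph{plank} over $\tau\in\I(1/L)$ is the set $\{\Gamma(t_\tau)+\sum_{j=1}^kb_j\Gamma^{(j)}(t_\tau):|b_j|\leq CL^{-j}\}$, where $C$ is any fixed constant. If each $g_\tau$ has Fourier support in the plank over $\tau$, then
\begin{align}
\Big\|\sum_\tau g_\tau\Big\|_{2K}^{2K}&\lesssim_\eps L^{K-1+\eps}\sum_\tau\|g_\tau\|_{2K}^{2K},\label{BDG}\\
\Big\|\sum_\tau g_\tau\Big\|_4^4&\lesssim\int\Big(\sum_\tau|g_\tau|^2\Big)^2.\label{CF}
\end{align}
The first is the theorem of Bourgain, Demeter and Guth \cite{BD,BDG}. The second is the C\'ordoba--Fefferman inequality \cite{D}, applied in the first two variables.

We also need decoupling for cones. Let $\Gamma_d$ be the moment curve in $\R^d$, $d\geq3$. If $g_J$, $J\in\I(1/D)$, has Fourier support in
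\begin{equation}\label{sector}
\Big\{\sum_{j=1}^db_j\Gamma_d^{(j)}(t_J):\ |b_1|\sim1,\ |b_j|\lesssim D^{1-j}\Big\},
\end{equation}
then
\begin{equation}\label{cone}
\Big\|\sum_Jg_J\Big\|_q^q\lesssim_\eps D^{\frac q2-1+\eps}\sum_J\|g_J\|_q^q,\qquad2\leq q\leq d(d-1).
\end{equation}
This follows from \cite{BDG} by the Pramanik--Seeger iteration; see \cite{BD,BGHS}.

The restriction theorem of Drury \cite{Dr} (of Fefferman and Zygmund when $k=2$) gives
\begin{equation}\label{drury}
\|Ew\|_{L^q(\R^k)}\lesssim\|w\|_{L^q[0,1]}\quad\text{for }q>K+1,\qquad Ew(x)=\int_0^1w(t)e(x\cdot\Gamma(t))\,dt .
\end{equation}

Lastly, we state the wave envelope type estimate. Let $\theta$ range over the dyadic intervals with length in $(\frac12R^{-1/k},R^{-1/k}]$. For $\tau\in\I(s)$ with $s\geq R^{-1/k}$, put $S_\tau=\sum_{\theta\subseteq\tau}|F_\theta|^2$, and let $V$ range over a tiling of $\R^k$ by translates of
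\[
\{x:|x\cdot\Gamma^{(j)}(t_\tau)|\leq R^{2/k}s^{2-j},\ 1\leq j\leq k\}.
\]
Let $W_V$ be the weight obtained from a fixed function comparable to $(1+|z|)^{-M}$, with $M$ large, by the affine map taking the centered unit cube to $V$. It is normalized by $\int W_V=|V|$. Set
\[
A_V(a)=\Big(\frac1{|V|}\int S_\tau^aW_V\Big)^{1/a}.
\]

\begin{theorem}[{Jeong--Oh \cite[Theorem 1.7]{JO}}]\label{envelope}
Let $r=K+1$. For all $\lambda,\eps>0$,
\[
\lambda^r|U_\lambda|\leq C_\eps R^\eps\sum_{\substack{R^{-1/k}\leq s\leq1\\ s\ \mathrm{dyadic}}}\ \sum_{\tau\in\I(s)}\ \sum_{V\in\G_\tau}|V|A_V(r/4)^{r/2},
\]
where $\G_\tau$ is the set of those $V$ for which $A_V(r/4)\geq(\lambda s/(C_\eps R^\eps))^2$.
\end{theorem}

In \cite{JO} the threshold involves the number of active intervals of length $s$. We have bounded that number by $1/s$, which only enlarges $\G_\tau$.

\subsection{Moments and square functions}

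The next three lemmas are proved in Section \ref{appendix}. The first is a rescaled form of \eqref{known} which is uniform in $R$.

\begin{lemma}[Moments with $\eps$-loss]\label{input}
Let $q\geq q_k$. For every $(N,R)$-family, every $\tau\in\I(s)$ with $s\geq R^{-1/k}$, and every choice of signs,
\[
\Big\|\sum_{I\subseteq\tau}\pm F_I\Big\|_q^q\lessapprox s^{\frac q2-1}\Big(1+(sN)^{\frac q2-K}\frac{N^k}R\Big)\E_\tau .
\]
\end{lemma}

\begin{lemma}[Coarse square functions]\label{coarse}
Let $\sigma$ be admissible. There is $\eta_0>0$ such that the following holds for families of type $\sigma$ and dyadic $L\leq N^{\eta_0}$. If $w_\tau\geq0$ and $\|w_\tau\|_1\lesssim1$, then
\[
\sum_{\tau\in\I(1/L)}|F_\tau|^2*w_\tau\leq C+|Y|,\qquad\text{where}\quad\|Y\|_2^2\lesssim L^{-1}\E .
\]
\end{lemma}

\begin{lemma}[Fine square functions]\label{fine}
Let $k\geq3$. Put $b=1$ if $k=3$, and $b=K'/2$ if $k\geq4$. For every $(N,R)$-family, every dyadic $D\leq N$, and every $a\geq K'$,
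\[
\sum_{J\in\I(1/D)}|F_J|^2\leq C+|Y|,\qquad\text{where}\quad\|Y\|_a^a\lessapprox(N/D)^{a-K'}D^{-b}\E .
\]
\end{lemma}

\section{Proof of Theorem \ref{level}}\label{levelproof}

\subsection{Small amplitudes}

For $2\leq q<2K$, let $\mathsf M(q)$ be the following assertion: for every admissible $\sigma$ with $p_\sigma>q$, all families of type $\sigma$ satisfy $\|F\|_q^q\lesssim_{\sigma,q}\E$. The assertion $\mathsf M(2)$ is trivial. Put
\[
q^+=q+\frac{2K-q}{K-1}.
\]

\begin{lemma}[Improving the exponent]\label{improve}
Assume $\mathsf M(q)$, and let $\sigma$ be admissible with $p_\sigma>q$. There is $\eta>0$ such that all families of type $\sigma$ satisfy
\[
|U_\lambda|\lesssim_\eps\lambda^{-q^++\eps}\E,\qquad1\leq\lambda\leq N^\eta .
\]
\end{lemma}

\begin{proof}
Choose an admissible $\sigma'>\sigma$ with $p_{\sigma'}>q$. Let $L\sim\lambda^{2K}$ be a power of $2$, and let $\tau$ range over $\I(1/L)$. If $\eta$ is small, then $RL^{-k}\geq(N/L)^{k-\sigma'}\geq 1$. Hence $F_\tau$ has Fourier support in the plank over $\tau$. By rescaling, thickening and $\mathsf M(q)$,
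\begin{equation}\label{blocks}
\|F_\tau\|_q^q\lesssim L^{1-q/2}\E_\tau .
\end{equation}
Choose kernels $P_\tau$ with $\|P_\tau\|_1\lesssim1$, whose Fourier transforms equal $1$ on the plank over $\tau$ and are supported in its double. Put $\mu=\lambda^{(K-2)/(K-1)}$, and write $F_\tau=u_\tau+v_\tau$, where
\[
u_\tau=P_\tau*\big(F_\tau1_{\{|F_\tau|\leq\mu L^{-1/2}\}}\big),\qquad v_\tau=P_\tau*\big(F_\tau1_{\{|F_\tau|>\mu L^{-1/2}\}}\big).
\]
By \eqref{blocks} and Young's inequality,
\[
\|u_\tau\|_{2K}^{2K}\lesssim\mu^{2K-q}L^{1-K}\E_\tau,\qquad\|v_\tau\|_2^2\lesssim\mu^{2-q}\E_\tau .
\]
So \eqref{BDG} gives $\|\sum u_\tau\|_{2K}^{2K}\lesssim_\eps L^\eps\mu^{2K-q}\E$.

Next let $S=\sum|v_\tau|^2$. By Cauchy--Schwarz, $|v_\tau|^2\lesssim|F_\tau|^2*|P_\tau|$. Lemma \ref{coarse} therefore gives $S\leq C+|Y|$ with $\|Y\|_2^2\lesssim L^{-1}\E$. At each point either $S\leq2C$ or $S\leq2|Y|$, so $S^2\leq2CS+4|Y|^2$. By \eqref{CF},
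\[
\Big\|\sum v_\tau\Big\|_4^4\lesssim(\mu^{2-q}+L^{-1})\E .
\]
Chebyshev's inequality now yields
\[
|U_\lambda|\lesssim_\eps\big(L^\eps\lambda^{-2K}\mu^{2K-q}+\lambda^{-4}\mu^{2-q}+L^{-1}\big)\E .
\]
Our choices give $\lambda^{-2K}\mu^{2K-q}=\lambda^{-4}\mu^{2-q}=\lambda^{-q^+}$ and $L^{-1}\lesssim\lambda^{-q^+}$.
\end{proof}

\begin{proposition}[Small amplitudes]\label{small}
The assertion $\mathsf M(q)$ holds for all $2\leq q<2K$. Moreover, if $\sigma>0$ is admissible, there are $\eta,c>0$ such that families of type $\sigma$ satisfy $|U_\lambda|\lesssim\lambda^{-p_\sigma-c}\E$ for $1\leq\lambda\leq N^\eta$.
\end{proposition}

\begin{proof}
We claim that $\mathsf M(q)$ implies $\mathsf M(q')$ whenever $q\leq q'<q^+$. Let $\sigma$ be admissible with $p_\sigma>q'$, and take $\eta$ from Lemma \ref{improve}. The set $\{|F|\leq1\}$ contributes at most $\E$ to $\int|F|^{q'}$. By Lemma \ref{improve}, the set $\{1<|F|\leq N^\eta\}$ contributes $O(\E)$. The rest contributes at most $N^{-\eta(p_\sigma-q')}\|F\|_{p_\sigma}^{p_\sigma}$, which is $O(\E)$ by Lemma \ref{input}. This proves the claim.

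Since $2K-q^+=\frac{K-2}{K-1}(2K-q)$, every $q<2K$ is reached from $q=2$ in finitely many steps. If $\sigma>0$, we can choose $q<p_\sigma$ with $q^+>p_\sigma$, and Lemma \ref{improve} gives the second statement.
\end{proof}

\subsection{Intermediate amplitudes}

\begin{proposition}[Intermediate amplitudes]\label{middle}
Let $\sigma>0$ be admissible and let $\eta>0$. There is $c>0$ such that families of type $\sigma$ satisfy $\lambda^{p_\sigma}|U_\lambda|\lesssim N^{-c}\E$ for $N^\eta\leq\lambda\leq N^{1/2-\eta}$.
\end{proposition}

\begin{proof}
Write $p=p_\sigma$ and $r=K+1<p$. By Theorem \ref{envelope}, it suffices to save a fixed power of $N$ in each of the $O(\log N)$ quantities
\[
T_s=\lambda^{p-r}\sum_{\tau\in\I(s)}\sum_{V\in\G_\tau}|V|A_V(r/4)^{r/2}.
\]
For any $q\geq q_k$, the definition of $\G_\tau$ gives
\begin{equation}\label{raise}
T_s\lessapprox\lambda^{p-q}s^{r-q}\sum_\tau\sum_{V\in\G_\tau}|V|A_V(r/4)^{q/2}.
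\end{equation}
Jensen's inequality gives $A_V(r/4)\leq A_V(q/2)$. Also, by Khintchine's inequality and Lemma \ref{input},
\begin{equation}\label{khin}
s^{r-q}\sum_\tau\sum_V|V|A_V(q/2)^{q/2}\lesssim s^{r-q}\sum_\tau\int S_\tau^{q/2}\lessapprox\big(s^{K-q/2}+N^{(q-p)/2}\big)\E .
\end{equation}
Let $\kappa>0$ be a small constant, to be fixed in Case 2.

\smallskip
\emph{Case 1: $s\leq N^{-\kappa}$.} Take $q=p-2\vartheta$, where $0<\vartheta\leq\kappa\sigma/2$ is small enough that $q\geq q_k$. Then \eqref{raise} and \eqref{khin} give
\[
T_s\lessapprox\lambda^{2\vartheta}\big(s^{\sigma+\vartheta}+N^{-\vartheta}\big)\E\leq\big(N^{-\kappa\sigma/2}+N^{-2\eta\vartheta}\big)\E .
\]

\emph{Case 2: $s>N^{-\kappa}$.} We take $q=p$ in \eqref{raise} and \eqref{khin}. Since $1\leq r/4<p/2$, H\"older's inequality gives
\begin{equation}\label{holder}
A_V(r/4)\leq A_V(1)^\omega A_V(p/2)^{1-\omega}
\end{equation}
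for some $\omega\in(0,1]$ depending only on $k$ and $p$. We assume that $\kappa\leq\eta/4$. Then $A_V(r/4)\gtrapprox N^{3\eta/2}$ for every $V\in\G_\tau$.

If $V\in\G_\tau$ and $A_V(1)\leq N^\eta$, then $A_V(1)\lessapprox N^{-\eta/2}A_V(p/2)$. Hence \eqref{holder} gives $A_V(r/4)\lessapprox N^{-\eta\omega/2}A_V(p/2)$. By \eqref{khin}, these boxes contribute $\lessapprox N^{-\eta\omega p/4}\E$ to \eqref{raise}.

For the other boxes we claim that, if $\kappa$ is small,
\begin{equation}\label{claim}
\sum_\tau\sum_{V:A_V(1)>N^\eta}|V|A_V(1)^{p/2}\lessapprox N^{-c_0+O(\kappa)}\E,
\end{equation}
where $c_0>0$ depends only on $k$ and $\sigma$. Given this, \eqref{holder}, H\"older's inequality for the sum, and \eqref{khin} show that these boxes contribute $\lessapprox N^{-\omega c_0+O(\kappa)}\E$. We then fix $\kappa$ small, and the proposition follows.

It remains to prove \eqref{claim}. Let $D$ be the largest power of $2$ not exceeding $\min(sR^{2/k},N)$. For small $\kappa$, the partition $\I(1/D)$ refines the intervals $\theta$. Let $\phi\geq0$ be an even Schwartz function on $\R$ with $\phi\geq1$ on $[-1,1]$ and with compact Fourier support. Put $\phi_D=D^{-1}\phi(\cdot/D)$, and let $*_1$ denote convolution in $x_1$.

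The box $V$ has length $\sim sR^{2/k}$ in the direction of the $x_1$ axis, so $W_V\lesssim W_V*_1\phi_D$. For $J,J'\in\I(1/D)$, the function $(F_J\overline{F_{J'}})*_1\phi_D$ vanishes unless $J$ and $J'$ are within $O(1/D)$ of each other. Therefore
\begin{equation}\label{deeper}
A_V(1)\lesssim\frac1{|V|}\int(S_\tau*_1\phi_D)W_V\lesssim\frac1{|V|}\int\Big(\sum_{J\in\I(1/D)}|F_J|^2\Big)*_1\phi_D\cdot W_V .
\end{equation}
If $D=N$, the right side is $O(1)$, and the sum in \eqref{claim} is empty. This always happens when $k=2$ and $\kappa<1-\sigma$.

We may thus assume that $k\geq3$ and $D\sim sR^{2/k}$. Apply Lemma \ref{fine} with $a=p/2=K'+k-\sigma$. When $A_V(1)>N^\eta$, the constant term can be absorbed into the left side of \eqref{deeper}. By Jensen's and Young's inequalities, the left side of \eqref{claim} is then
\[
\lesssim s^{-1}\|Y\|_{p/2}^{p/2}\lessapprox s^{-1}(N/D)^{k-\sigma}D^{-b}\E\lesssim N^{O(\kappa)}R^{-(2b+k-2\sigma)/k}\E .
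\]
For $k=3$ we have $2b+k-2\sigma=5-2\sigma>0$. For $k\geq4$ we have $2b+k-2\sigma=K-2\sigma>K-2k\geq0$. This proves \eqref{claim}.
\end{proof}

\subsection{Large amplitudes}

For a dyadic interval $\tau$ of length $s\geq1/N$, define the norm
\[
\|x\|_\tau=\max\Big(\max_{1\leq j\leq k}s^j|x\cdot\Gamma^{(j)}(t_\tau)|,\ |x_k|/R\Big).
\]
Write $\|x\|=\|x\|_{[0,1)}\sim|x|$. Balls and separation refer to $\|\cdot\|$ unless we say otherwise. If $s^kR\geq 1$, rescaling takes $\|\cdot\|_\tau$ to $\|\cdot\|$ and $|m_\tau|$ to $|m|$.

The unit ball of $\|\cdot\|_\tau$ has volume comparable to $v_s=s^{-K'}\min(s^{-k},R)$. On the Fourier support of $m_\tau$ we have $|y\cdot(\xi-\Gamma(t_\tau))|\lesssim\|y\|_\tau$ for every $y$. Since $|m_\tau|\leq1$, the inequalities of Bernstein and of Plancherel--P\'olya give
\begin{gather}
|m_\tau(x+y)-e(y\cdot\Gamma(t))m_\tau(x)|\lesssim\|y\|_\tau\qquad(t\in\tau),\label{bern}\\
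\sum_{x\in X}|m_\tau(x)|^q\lesssim v_s^{-1}\int|m_\tau|^q\qquad\text{if $X$ is $1$-separated in $\|\cdot\|_\tau$.}\label{sample}
\end{gather}

Fix $q>K+1$. Given $Q\geq2$ and a finite set $X$ on which $|m_\tau|\geq1/Q$, put
\[
\Phi_\tau(X)=\sum_{x\in X}\big(|m_\tau(x)|^q-Q^{-q}\big),
\]
and write $\Phi=\Phi_{[0,1)}$. The point of the next lemma is that no constant factor is lost in \eqref{stepest}.

\begin{lemma}[One step of the descent]\label{step}
There are constants $A_0,C_0,C$ such that the following holds for $(N,R)$-families. Suppose that $\Lambda=\min(N,R)\geq Q^{A_0}$, and put
\[
\Delta=\exp\sqrt{\log\Lambda\,\log Q},\qquad\rho=Q^{-C\sqrt{\log Q/\log\Lambda}} .
\]
Let $L$ be a uniformly random power of $2$ in one of the two ranges
\[
\text{\rm(i)}\quad\Lambda^{\frac1{3k}}\leq L\leq\Lambda^{\frac1{2k}};\qquad\qquad\text{\rm(ii)}\quad R^{\frac1k}\leq L\leq R^{\frac2{2k-1}},\ \text{ allowed only if }R\leq N .
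\]
Let $X$ be a finite $\Delta$-separated set on which $|m|\geq1/Q$. Then there are random sets $X_\tau\subseteq X$, $\tau\in\I(1/L)$, such that $X_\tau$ is $\Delta$-separated in $\|\cdot\|_\tau$, $|m_\tau|\geq1/Q$ on $X_\tau$, and
\begin{equation}\label{stepest}
\mathbb E\avg_{\tau\in\I(1/L)}\Phi_\tau(X_\tau)\geq\rho\,\Phi(X)-CQ^q\Delta^{-1/k}\#X .
\end{equation}
If $X$ is only $1$-separated, but $|m|\geq C_0/Q$ on $X$, then the same conclusion holds with $\rho/C$ in place of $\rho$.
\end{lemma}

\begin{proof}
We have $Q^{\sqrt{A_0}}\leq\Delta\leq\Lambda^{1/\sqrt{A_0}}$, and we take $A_0$ large.

\emph{Step 1: a single cluster.} Let $L\leq\Lambda$ be any power of $2$. Let $Z\subseteq X$ be a nonempty set contained in a ball $B(z,L/\Delta)$. Put $w(t)=m_\tau(z)$ for $t\in\tau\in\I(1/L)$. Since $m=\avg_\tau m_\tau$ and $\|y\|_\tau\lesssim\|y\|/L$, \eqref{bern} gives
\[
m(x)=Ew(x-z)+O(1/\Delta),\qquad x\in Z .
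\]
The error is at most $|m(x)|/2$. The set $Z$ is $1$-separated and $Ew$ has bounded Fourier support, so \eqref{drury} gives
\begin{equation}\label{cluster1}
\sum_{x\in Z}|m(x)|^q\leq C_1\avg_\tau|m_\tau(z)|^q .
\end{equation}
In particular $\#Z\lesssim Q^q$. Taking $L\sim\Lambda$, we find that
\begin{equation}\label{sparse}
\text{every ball of radius }\Lambda/(2\Delta)\text{ contains }O(Q^q)\text{ points of }X .
\end{equation}

Suppose now that $X$ is $\Delta$-separated. By van der Corput's lemma, the functions $e((x-z)\cdot\Gamma(t))$, $x\in Z$, have pairwise inner products $O(\Delta^{-1/k})$ in $L^2[0,1]$. Their Gram matrix therefore has norm $1+O(Q^q\Delta^{-1/k})$. Hence
\[
\sum_{x\in Z}|Ew(x-z)|^q\leq\Big(\sum_{x\in Z}|Ew(x-z)|^2\Big)^{q/2}\leq\big(1+O(Q^q\Delta^{-1/k})\big)\|w\|_q^q .
\]
Since $|w|\leq1$ and $Z$ is nonempty, it follows that
\begin{equation}\label{cluster2}
\Phi(Z)\leq\avg_\tau\big(|m_\tau(z)|^q-Q^{-q}\big)_++O(Q^q\Delta^{-1/k}).
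\end{equation}
In the $1$-separated case, choose $C_0^q\geq2C_1$. Then \eqref{cluster1} gives \eqref{cluster2} with $\Phi(Z)/(2C_1)$ on the left.

\emph{Step 2: selecting clusters.} Now let $L$ be random, as in the statement. Put $G=\Delta^{1+(k-1)(2k+2)}$. Since $L\le\Lambda^{2/3}$, we have $2LG\leq\Lambda/(2\Delta)$. Order $X$ uniformly at random, independently of $L$. For $x\in X$, let $z(x)$ be the first point of $X\cap B(x,2LG)$. We \emph{keep} $x$ if $\|x-z(x)\|\leq L/\Delta$, and we then call $z(x)$ a \emph{center}.

Distinct centers are more than $LG$ apart. Indeed, suppose that $x,x'$ are kept and $\|z(x)-z(x')\|\leq LG$. Then both centers lie in both $B(x,2LG)$ and $B(x',2LG)$, so they coincide.

Let $n_x(u)=\#(X\cap B(x,u))$. Given $L$, the point $x$ is kept with probability $n_x(L/\Delta)/n_x(2LG)$. By \eqref{sparse}, $\log n_x$ is a nondecreasing function with values in $[0,O(\log Q)]$ on the relevant range of radii. The sum over $L$ therefore telescopes:
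\[
\sum_L\big(\log n_x(2LG)-\log n_x(L/\Delta)\big)\lesssim\log\Delta\,\log Q .
\]
There are $\gtrsim\log\Lambda$ values of $L$. By Jensen's inequality, $x$ is kept with probability at least $\exp(-C\log\Delta\log Q/\log\Lambda)=\rho$. Apply \eqref{cluster2} to the set of kept points belonging to each center. This gives
\begin{equation}\label{centers}
\mathbb E\sum_{z\ \mathrm{center}}\avg_\tau\big(|m_\tau(z)|^q-Q^{-q}\big)_+\geq\rho\,\Phi(X)-O(Q^q\Delta^{-1/k}\#X),
\end{equation}
with $\rho/(2C_1)$ in place of $\rho$ in the $1$-separated case.

\emph{Step 3: separating the centers.} Call $\tau$ \emph{bad} for a center $z$ if another center $z'$ satisfies $\|z-z'\|_\tau\leq\Delta$. In both ranges (i) and (ii) we have $L^{k-1}\leq\Lambda$ and $\min(L^k,R)\leq\Lambda$. So such a $z'$ satisfies $\|z-z'\|\lesssim\Delta\Lambda$, and by \eqref{sparse} there are $O(\Delta^{2k}Q^q)=O(\Delta^{2k+1})$ candidates for it.

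Fix a candidate $z'$. The polynomial $(z-z')\cdot\Gamma'(t)$ has degree at most $k-1$, and its supremum on $[0,1]$ is $\gtrsim LG$. If $\|z-z'\|_\tau\leq\Delta$, then it is $O(L\Delta)$ throughout $\tau$. By the Remez inequality, these $\tau$ have total length $\lesssim(\Delta/G)^{1/(k-1)}=\Delta^{-2k-2}$. Thus the proportion of $\tau$ which are bad for $z$ is $O(1/\Delta)$.

Let $X_\tau$ consist of the centers $z$ for which $\tau$ is not bad and $|m_\tau(z)|\geq1/Q$. Since $|m_\tau|\leq1$, removing the bad pairs from \eqref{centers} costs $O(\#X/\Delta)$. This proves \eqref{stepest}.
\end{proof}

\begin{proposition}[Large amplitudes]\label{large}\leavevmode
\begin{enumerate}
\item[(a)] In every dimension $k\geq1$, $(N,N^k)$-families satisfy $\int|m|^{q}\lesssim N^{-K}\E$ for $q>2K$.
\item[(b)] Let $k\geq2$, $0<\sigma<k$ and $q>\max(K+1,2K')$. There is $\eta>0$ such that families of type $\sigma$ satisfy
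\[
|\{|m|>\delta\}|\lesssim\delta^{-q}N^{-K'}R^{-1}\E,\qquad N^{-\eta}\leq\delta\leq1 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $k=1$, (a) follows from $\int|m|^q\leq\int|m|^2=\E/N$. Let $k\geq2$. We first describe an iteration which is common to both parts.

Fix $q_0>K+1$ and $0<\eps<1$, and use Lemma \ref{step} with exponent $q_0$. Let $X$ be a maximal $1$-separated subset of $\{|m|>\delta\}$. It is finite, and $|\{|m|>\delta\}|\lesssim\#X$. Put $Q=C_0/\delta$, where we may assume that $C_0\geq2$. Then $\Phi(X)\geq\delta^{q_0}\#X/2$.

Apply the $1$-separated case of Lemma \ref{step} to $X$. Then rescale each resulting $\tau$, apply the $\Delta$-separated case to $X_\tau$, and continue in this way. All intervals in one generation have the same parameters $(N',R')$. We use the same random $L$ for all of them, and fix an outcome which is at least as good as the expectation. The parameter $\Delta$ does not increase from one generation to the next, so the separation hypothesis persists. All the sets that occur are subsets of $X$.

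Let $\Lambda_j$ be the value of $\Lambda$ at the $j$th step. We will arrange that $\Lambda_j\geq Q^A$ for a large constant $A\geq A_0$, and that either the number of steps is bounded or $\log\Lambda_j$ decreases geometrically. In either case,
\[
\prod_j\rho_j\geq Q^{-O(A^{-1/2})},\qquad\sum_jQ^{q_0}\Delta_j^{-1/k}\lesssim Q^{q_0-\sqrt A/k},
\]
with constants independent of $A$. Choose $A$ large in terms of $\eps$. Then the product is at least $Q^{-\eps}$, and the sum is negligible compared with $Q^{-\eps}\delta^{q_0}$. If $s$ is the length of the intervals in the last generation, then \eqref{stepest} and \eqref{sample} give
\begin{equation}\label{descent}
\delta^{q_0+\eps}|\{|m|>\delta\}|\lesssim\avg_{\tau\in\I(s)}v_s^{-1}\int|m_\tau|^{q_0}.
\end{equation}

(a) Take $q_0=2K$. Here $\Lambda=N'$ at every stage. Take steps of type (i) as long as $N'\geq Q^A$. Each step multiplies $\log N'$ by at most $1-\frac1{3k}$. We arrive at \eqref{descent} with $sN<Q^A$. (If $N<Q^A$, no step is taken, and \eqref{descent} is Chebyshev's inequality.) By rescaling and \eqref{BDG},
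\[
\int|m_\tau|^{2K}\lesssim Q^\eps(sN)^{-K-1}\sum_{I\subseteq\tau}\|f_I\|_2^2 .
\]
Since $v_s=s^{-K}$, we obtain $|\{|m|>\delta\}|\lesssim\delta^{-2K-2\eps}N^{-K}\E$ for all $0<\delta\leq1$. Integrating in $\delta$ proves (a).

(b) Take $\max(K+1,2K')<q_0<q$ and $\eps\leq q-q_0$. Take steps of type (i) as long as $R'>N'$, and then take one step of type (ii).

The ratio $(N')^k/R'\sim N^\sigma$ does not change. So while $R'>N'$ we have $\Lambda=N'\gtrsim N^{\sigma/(k-1)}$, and the number of steps is therefore $O_\sigma(1)$. A step of type (i) replaces $\Lambda$ by at least $\Lambda^{1/2}$. Hence every $\Lambda_j$ exceeds a fixed positive power of $N$, and $\Lambda_j\geq Q^A$ if $\eta$ is small.

We arrive at \eqref{descent} with $s\leq R^{-1/k}$, so that $v_s=s^{-K'}R$. Now slice, rescale, apply part (a) in dimension $k-1$, and integrate in $x_k$. This gives
\[
\int|m_\tau|^{q_0}\lesssim(sN)^{-K'-1}\sum_{I\subseteq\tau}\|f_I\|_2^2 .
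\]
The right side of \eqref{descent} is thus $O(N^{-K'}R^{-1}\E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
Let $\sigma=k-1/\beta$ and $p=p_\sigma$. Choose $q$ with $\max(K+1,2K')<q<p$. We have $U_\lambda=\{|m|>\delta\}$ for $\delta=\lambda N^{-1/2}$, and $N^{K'}R\sim N^{p/2}$. For small $\eta$, Proposition \ref{large}(b) therefore gives
\[
\lambda^p|U_\lambda|\lesssim(N^{1/2}/\lambda)^{-(p-q)}\E\qquad\text{for }\lambda\geq N^{1/2-\eta}.
\]
Proposition \ref{small} covers $\lambda\leq N^\eta$, and Proposition \ref{middle} covers the remaining range.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

We must pass from bounded functions to general ones without pigeonholing the amplitudes.

First, our estimates for families persist if the caps are enlarged by a constant factor $C$. Indeed, let $C'$ be a power of $2$ which is large in terms of $C$. Split the intervals $I$ according to the residue of $Nt_I$ modulo $C'$. For each class, use the affine symmetry $t\mapsto t+t_0$ of the curve to move the points $t_I$ to the midpoints of the intervals in $\I(C'/N)$. Each class then becomes an $(N/C',R/(C')^k)$-family of the same type.

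\begin{proof}[Proof of Theorem \ref{main}]
The case $p=2$ is orthogonality, so let $p>2$. Let $\Theta(\lambda)$ be the least constant such that $|U_\lambda|\leq\Theta(\lambda)\E$ for all collections of Schwartz functions $f_I$ which are bounded by $C$ and have Fourier support in the enlarged caps. We have $\Theta(\lambda)\lesssim\lambda^{-2}$, and $\Theta(\lambda)=0$ for $\lambda>CN^{1/2}$. With $\sigma=k-1/\beta$, we claim that
\begin{equation}\label{summable}
\Big(\sum_{\lambda\in2^{\mathbb Z}}\lambda\,\Theta(\lambda)^{1/p}\Big)^p\lesssim1+N^{(p-p_\sigma)/2}.
\end{equation}
For $\sigma>0$ this follows from Theorem \ref{level} by summing geometric series. For $\sigma=0$, choose $q$ strictly between $p$ and $2K$. If $p<2K$, then $\Theta(\lambda)\lesssim\lambda^{-q}$ by Proposition \ref{small}. If $p>2K$, then $\Theta(\lambda)\lesssim\lambda^{-q}N^{q/2-K}$ by Proposition \ref{large}(a). Either bound gives \eqref{summable}.

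Now let $f_I\in L^p$ have Fourier support in $\gamma_I$. Each $\gamma_I$ lies in a parallelepiped whose double is contained in an enlarged cap. So we can choose Schwartz kernels $P_I$ with $\|P_I\|_1\lesssim1$, with $f_I=P_I*f_I$, and with Fourier support in the enlarged cap. For $j\in\mathbb Z$, put
\[
Z_{I,j}=\{2^{j-1}<|f_I|\leq2^j\},\qquad g_j=\sum_IP_I*(f_I1_{Z_{I,j}}).
\]
Then $\sum_If_I=\sum_jg_j$. The sets $Z_{I,j}$ are bounded, so the summands of $g_j$ are Schwartz. They are $O(2^j)$, and their squared $L^2$ norms are $O(2^{2j}|Z_{I,j}|)$. Hence
\[
|\{|g_j|>2^j\lambda N^{1/2}\}|\lesssim\Theta(\lambda)N^{-1}\sum_I|Z_{I,j}| .
\]
For dyadic $\lambda$, let $g_{j,\lambda}$ be the restriction of $g_j$ to the set where $2^j\lambda N^{1/2}<|g_j|\leq2^{j+1}\lambda N^{1/2}$. For fixed $\lambda$ and $x$, the nonzero values $|g_{j,\lambda}(x)|$ grow geometrically with $j$. Therefore
\[
\Big\|\sum_j|g_{j,\lambda}|\Big\|_p^p\lesssim\sum_j\|g_{j,\lambda}\|_p^p\lesssim\lambda^p\,\Theta(\lambda)N^{\frac p2-1}\sum_I\|f_I\|_p^p .
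\]
Summing in $\lambda$ by the triangle inequality and using \eqref{summable}, we get
\[
D_p(N,R)\lesssim N^{\frac p2-1}\big(1+N^{(p-p_\sigma)/2}\big).
\]
This is \eqref{mainest}, because $N^{p_\sigma/2}=N^{K'}R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sums}]
We may assume that $N$ is a power of $2$, that the sum runs over $0\leq n<N$, and that $H=[0,N^{-\sigma}]$. By convexity we may also assume that $|a_n|=1$. Put $R=N^{k-\sigma}$. Let $\psi$ be a Schwartz function with $|\psi|\geq1$ on $[0,1]$ and with Fourier support in $(0,c)$, where $c$ is small. For $I=[\frac nN,\frac{n+1}N)$, the function
\begin{equation}\label{localized}
f_I(y)=a_n\,e\big(y\cdot\Gamma(n/N)\big)\,\psi(y_k/R)\prod_{j<k}\psi(y_j/N^k)
\end{equation}
has Fourier support in $\gamma_I$. Apply Theorem \ref{main}, substitute $y_j=N^jx_j$, and use periodicity in $x_1,\ldots,x_{k-1}$. This proves \eqref{sumest}, except when $k=3$ and $2\leq\sigma<5/2$.

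For that range we use a theorem of Maldague and Oh \cite[Theorem 1.1]{MO}. For $k=3$ and $0\le\sigma<3$, it bounds the left side of \eqref{sumest} by
\[
C_\eps N^\eps\big(N^{\frac p2-\sigma}+N^{1+\sigma(p-7)/3}+N^{p-6}\big).
\]
The middle term is dominated by the last when $p\geq7$. Enlarging $H$ by a factor of at most $N^\eps$ makes the resulting two-term bound uniform in $0\le\sigma\leq3$. Applying it to subsums over intervals shows that Lemma \ref{input} holds with $q_3=7$ for the families \eqref{localized}, divided by a constant, and for their rescaled subfamilies. Section \ref{levelproof} applies Lemma \ref{input} only to the given family and to its rescaled subfamilies. Its other requirements for $k=3$ are $p_\sigma>7$ and $5-2\sigma>0$. So the conclusion of Theorem \ref{level} holds for \eqref{localized} whenever $0<\sigma<5/2$, and integrating in $\lambda$ gives \eqref{sumest}.

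In both of the exceptional cases we have $p=K+1$, and the right side of \eqref{sumest} is comparable to $N^{p-K}$. Take $a_n=1$ and $H=[0,N^{-\sigma}]$. With $x_j=y_j/N^j$, the sum divided by $N$ tends to $E1(y)$. By periodicity and Fatou's lemma, the lower limit of $N^{K-p}$ times the integral is at least $\int_{y_k\geq0}|E1|^{K+1}$. This is infinite by the theorem of Arkhipov, Chubarikov and Karatsuba \cite{ACK}.
\end{proof}

\section{Appendix: Proofs of the moment and square function lemmas}\label{appendix}

\begin{proof}[Proof of Lemma \ref{input}]
We have $\|f_I\|_q^q\leq\|f_I\|_2^2$. By rescaling, it therefore suffices to prove \eqref{known} for $p=q\geq q_k$ with loss $N^\eps$, uniformly in $1\leq R\leq N^k$.

By thickening, we may round $R$ down to one of finitely many powers of $N$, at a cost of $N^\eps$. The value $R=1$ is covered by slicing and \eqref{BDG} in dimension $k-1$, interpolated with the trivial $L^\infty$ bound. This settles the case $k\geq4$, and also the case $k\in\{2,3\}$ with $R\geq N$.

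Let $k\in\{2,3\}$ and $R<N$. Since $q\geq2K'+2$, we have $D_q(N,N)\lessapprox N^{q-K'-2}$. It therefore suffices to show that
\begin{equation}\label{monotone}
D_q(N,R)\lesssim(N/R)D_q(N,N).
\end{equation}
Write $\xi=(\xi',\xi_k)$. The coordinate $a_k$ in the definition of $\gamma_I$ equals $\xi_k-P(\xi')$, where $P=\xi_1^2$ if $k=2$, and $P=3\xi_1\xi_2-2\xi_1^3$ if $k=3$. Let $T(u)$ be the Fourier multiplier on $\R^{k-1}$ with symbol $e(uP)$. After the projection of $\gamma_I$ is rescaled to unit size, $P$ becomes an affine function plus $N^{-k}P$. So $T(u)$ has $L^q$ norm $O((1+|u|N^{-k})^C)$ on functions with Fourier support in that projection.

Take a Schwartz function $\psi$ with $\psi(0)=1$ and with Fourier support in $[-1,1]$. Put
\[
G_{I,v}(x)=\psi\Big(\frac{x_k-v}N\Big)\big[T(x_k-v)f_I(\cdot,v)\big](x'),\qquad G_v=\sum_IG_{I,v}.
\]
For fixed $v$, the function $G_{I,v}$ has Fourier support in the cap with parameters $(N,N)$, and $\|G_{I,v}\|_q^q\lesssim N\|f_I(\cdot,v)\|_q^q$. For fixed $x$, the function $v\mapsto G_v(x)$ has Fourier support in $[-2/R,2/R]$, and it equals $\sum_If_I(x)$ at $v=x_k$. By Bernstein's inequality,
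\[
\Big|\sum_If_I(x)\Big|^q\lesssim R^{-1}\int|G_v(x)|^q\,dv .
\]
Integrating in $x$ proves \eqref{monotone}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coarse}]
Expand $|F_\tau|^2=\sum_{I,I'\subseteq\tau}F_I\overline{F_{I'}}$, and put $h=N|t_I-t_{I'}|$. Since $|F_I|\leq N^{-1/2}$, the terms with $h\leq1$ contribute $O(1)$ in total. Let $Y$ be the sum of the other terms $(F_I\overline{F_{I'}})*w_\tau$.

On the Fourier support of such a term,
\[
\xi_1=t-t',\qquad\xi_2=t^2-(t')^2+O(\nu),\qquad t\in I,\ t'\in I',
\]
where $\nu=N^{-2}$ if $k\geq3$, and $\nu=R^{-1}$ if $k=2$. Thus $\xi$ determines $t_I-t_{I'}$ to within $O(1/N)$, and it determines $t_I+t_{I'}$ to within $O(1/N+N\nu/h)$. So each frequency belongs to $O(1+N^2\nu/h)$ of these supports, all with comparable $h$. By Plancherel and Cauchy--Schwarz,
\[
\|Y\|_2^2\lesssim\sum_I\ \sum_{2\leq h\leq N/L}\Big(1+\frac{N^2\nu}h\Big)\frac{\|F_I\|_2^2}N\lesssim\big(L^{-1}+N\nu\log N\big)\E .
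\]
Since $\sigma<1$ when $k=2$, the quantity $N\nu$ is at most a fixed negative power of $N$ in every case. The lemma follows for small $\eta_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fine}]
Let $g=\sum_J|F_J|^2$, so that $0\le g\leq N/D$. Take a smooth Littlewood--Paley decomposition of $g$ in the variable $x_1$. The part with $|\xi_1|\lesssim1/N$ involves only the products $F_I\overline{F_{I'}}$ with $|t_I-t_{I'}|\lesssim1/N$, so it is $O(1)$. Let $Y$ be the rest. Then $\|Y\|_\infty\lesssim N/D$, and it suffices to treat $a=K'$.

The function $Y$ is a sum of $O(\log N)$ pieces $\sum_Jg_J$, where $g_J$ is the part of $|F_J|^2$ with $|\xi_1|\sim\varrho$, for some dyadic $\varrho\geq1/N$. Fix $x_k$, and put $d=k-1$. Take a point of $\gamma_I$, $I\subseteq J$, and subtract $\Gamma(t_J)$. For $j\leq d$, its $j$th coordinate in the basis $\Gamma^{(j)}(t_J)/j!$ is
\[
(t-t_J)^j+\sum_{2\leq i\leq j}\binom jia_i(t-t_J)^{j-i}.
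\]
For two such points with $|t-t'|\sim\varrho$, these coordinates differ by $O(\varrho D^{1-j})$. Hence $g_J(\cdot,x_k)$ has Fourier support in the dilate by $\varrho$ of the set \eqref{sector}. We claim that
\[
\Big\|\sum_Jg_J\Big\|_{K'}^{K'}\lessapprox D^{K'-1-b}\sum_J\|g_J\|_{K'}^{K'} .
\]
For $d\geq3$ this is \eqref{cone} on each slice, because $K'=d(d+1)/2\leq d(d-1)$. For $d=2$ we have $K'=3$, and the sets \eqref{sector} are covered by boundedly overlapping rectangles. The claim then follows by interpolation between $L^2$ and $L^\infty$.

Finally, slicing, rescaling and \eqref{BDG} in dimension $d$ give
\[
\|g_J\|_{K'}^{K'}\lesssim\|F_J\|_{2K'}^{2K'}\lessapprox D^{1-K'}\E_J .
\]
Summing over $J$ and over the pieces, we obtain $\|Y\|_{K'}^{K'}\lessapprox D^{-b}\E$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ACK} G. I. Arkhipov, V. N. Chubarikov and A. A. Karatsuba, \emph{Trigonometric sums in number theory and analysis}, de Gruyter, 2004.

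\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, Sobolev improving for averages over curves in $\R^4$, \emph{Adv. Math.} 393 (2021).

\bibitem{B} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, \emph{Geom. Funct. Anal.} 3 (1993).

\bibitem{BD} J. Bourgain and C. Demeter, The proof of the $l^2$ decoupling conjecture, \emph{Ann. of Math.} 182 (2015).

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three, \emph{Ann. of Math.} 184 (2016).

\bibitem{CKR} G. Calinescu, H. Karloff and Y. Rabani, Approximation algorithms for the $0$-extension problem, \emph{SIAM J. Comput.} 34 (2005).

\bibitem{D} C. Demeter, \emph{Fourier restriction, decoupling, and applications}, Cambridge University Press, 2020.

\bibitem{DGW} C. Demeter, L. Guth and H. Wang, Small cap decouplings, \emph{Geom. Funct. Anal.} 30 (2020).

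\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, Sharp Strichartz estimates on the one-dimensional torus, arXiv:2609.18670.

\bibitem{Dr} S. W. Drury, Restrictions of Fourier transforms to curves, \emph{Ann. Inst. Fourier} 35 (1985).

\bibitem{FGM} Y. Fu, L. Guth and D. Maldague, Sharp superlevel set estimates for small cap decouplings of the parabola, \emph{Rev. Mat. Iberoam.} 39 (2023).

\bibitem{GM1} L. Guth and D. Maldague, Amplitude dependent wave envelope estimates for the cone in $\R^3$, preprint, 2022.

\bibitem{GM2} L. Guth and D. Maldague, Small cap decoupling for the moment curve in $\R^3$, \emph{Anal. PDE} 17 (2024).

\bibitem{GMW} L. Guth, D. Maldague and H. Wang, Improved decoupling for the parabola, arXiv:2009.07953.

\bibitem{JO} S. Jeong and C. Oh, Amplitude dependent wave envelope type estimates for moment curves and applications, arXiv:2611.26581.

\bibitem{J} B. Johnsrude, Small cap decoupling for the parabola with logarithmic constant, arXiv:2305.00125.

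\bibitem{Ka} R. Kaufman, On Hausdorff dimension of projections, \emph{Mathematika} 15 (1968).

\bibitem{LY} Z. K. Li and P.-L. Yung, An improved high-low method for the parabola, arXiv:2609.33949.

\bibitem{MO} D. Maldague and C. Oh, On the small cap decoupling for the moment curve in $\R^3$. The statement used here is also reproduced in \cite[Section 1.1]{JO}.

\bibitem{MN} M. Mendel and A. Naor, Ramsey partitions and proximity data structures, \emph{J. Eur. Math. Soc.} 9 (2007).

\bibitem{T} T. Tao, The Bochner--Riesz conjecture implies the restriction conjecture, \emph{Duke Math. J.} 96 (1999).

\bibitem{W} T. D. Wooley, Nested efficient congruencing and relatives of Vinogradov's mean value theorem, \emph{Proc. London Math. Soc.} 118 (2019).

\bibitem{X1} \emph{Parabola decoupling inequalities with constant loss}, arXiv:2612.14426.

\bibitem{X2} \emph{Lossless subcritical decoupling for positively curved hypersurfaces}, arXiv:2612.48329.

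\end{thebibliography}

\end{document}
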